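\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\mS}{\mathfrak{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ol}{\overline}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\TP}{\operatorname{TP}}
\newcommand{\TCn}{\operatorname{TC}^{-}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\HP}{\operatorname{HP}}
\newcommand{\HCn}{\operatorname{HC}^{-}}
\newcommand{\Fil}{\operatorname{Fil}}
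\newcommand{\perf}{\operatorname{perf}}

\begin{document}

\title[Non-commutative Fontaine--Laffaille theory]{Fontaine--Laffaille modules and Kontsevich's Frobenius conjecture for non-commutative varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich conjectured that, for a smooth proper dg category over $\Z_p$, the periodic cyclic complexes with differentials $b+\tau B$ and $b+p\tau B$ have canonically isomorphic homology. We prove this conjecture for odd $p$ when the Hochschild homology of the special fibre lies in degrees $|m|\leq p-1$. More generally, for a family of such categories over a small smooth $W(k)$-algebra, we show that periodic cyclic homology, including its torsion, is a Fontaine--Laffaille module with respect to the Hodge filtration, the Gauss--Manin connection and the cyclotomic Frobenius. As an application, we compute the torsion in $K(1)$-local $K$-theory of a geometric generic fibre from Hochschild homology. Finally, we show that for $p\geq5$ the conjecture fails if degrees $|m|\leq p+1$ are allowed.
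\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the integral relation between Frobenius and the Hodge filtration on the periodic cyclic homology of a smooth proper category.

\begin{notation}
Let $p$ be an odd prime, $k$ a perfect field of characteristic $p$, and $W=W(k)$. Let $R$ be the $p$-adic completion of an \'etale $W[x_1^{\pm1},\dots,x_d^{\pm1}]$-algebra such that $\ol R=R/p$ is a domain. The case $R=W$ is included. Let $\varphi$ be the Frobenius lift of $R$ with $\varphi(x_i)=x_i^p$, and put $\Omega=\bigoplus_i R\,dx_i$. An $R$-linear category means a small idempotent-complete $R$-linear stable $\infty$-category $\sT$, and $\ol\sT=\sT\otimes_R\ol R$. All variants of Hochschild homology are $p$-completed, and gradings are homological.
\end{notation}

Mazur \cite{Maz} showed that the Hodge filtration of a smooth proper $W$-scheme governs the divisibility of its crystalline Frobenius. Fontaine and Laffaille \cite{FL} axiomatized the resulting structure, and Faltings \cite{Fa} extended it to families.

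\begin{defn}\label{FLdef}
A Fontaine--Laffaille module over $R$ is a finitely generated $R$-module $V$ with a finite decreasing filtration $F^\bullet V$ by direct summands, $\varphi$-semilinear maps $\varphi_j:F^jV\to V$, and an integrable connection $\nabla$, subject to the following conditions.
\begin{itemize}
\item[(1)] $\varphi_{j-1}=p\varphi_j$ on $F^jV$.
\item[(2)] Let $\widetilde V$ be the quotient of $\bigoplus_jF^jV$ which identifies $v\in F^jV$, placed in the summand $j-1$, with $pv$, placed in the summand $j$. Then the maps $\varphi_j$ induce an isomorphism $\varphi^*\widetilde V\simeq V$.
\item[(3)] $\nabla F^jV\subset F^{j-1}V\otimes\Omega$ and $\nabla\circ\varphi_j=(\varphi_{j-1}\otimes\frac{d\varphi}{p})\circ\nabla$.
\end{itemize}
\end{defn}

By theorems of Fontaine--Messing \cite{FM}, Kato \cite{Kato} and Faltings \cite{Fa}, the de Rham cohomology of a smooth proper scheme has this structure in degrees that are small compared with $p$.

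For a smooth proper $R$-linear category $\sT$, de Rham cohomology is replaced by periodic cyclic homology $\HP_*(\sT/R)$. This is the homology of $C_\bullet(\sT)((\tau))$ with differential $b+\tau B$, where $C_\bullet(\sT)$ is the Hochschild complex and $\deg\tau=-2$. Its Hodge filtration $F^j\HP_i$ is the image of $\tau^j\pi_{i+2j}\HCn(\sT/R)$. Let $\widetilde{\HP}_*(\sT/R)$ be the homology for the differential $b+p\tau B$. It plays the role of $\widetilde V$. Kontsevich proposed the following conjecture, which we state in the $\Z$-graded case; see also Kaledin's address \cite{Ka1}.

\begin{conj}[Kontsevich \cite{Ko}, for $R=\Z_p$]\label{conj}
For a smooth proper $R$-linear category $\sT$, there is a canonical isomorphism
\[
\varphi^*\widetilde{\HP}_*(\sT/R)\simeq\HP_*(\sT/R).
\]
\end{conj}

Earlier work addresses the conjecture modulo $p$ or after inverting $p$. Modulo $p$ it predicts the Hodge-to-de Rham degeneration, which Kaledin \cite{Ka2} and Mathew \cite{Mathew} proved under bounds on Hochschild (co)homology. Petrov, Vaintrob and Vologodsky \cite{PVV} constructed a Fontaine--Laffaille structure modulo $p$ over a curve, when Hochschild homology vanishes in degrees $|m|\geq p-2$. The comparison $\TP(\ol\sT)\simeq\HP(\sT/W)$ of Scholze and of Petrov--Vologodsky \cite{PV} gives a Frobenius on $\HP_*(\sT/W)[1/p]$. Matsumoto \cite{Ma1,Ma2} attached Breuil--Kisin modules and Galois representations to $\sT$ and proved rational comparison theorems for them. Our first result is the integral statement.

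\begin{defn}
A smooth proper $R$-linear category $\sT$ has width $\leq a$ if $\HH_m(\sT_s/k(s))=0$ for all $|m|>a$ and all closed points $s$ of $\operatorname{Spec}\ol R$. Equivalently, the perfect complex $\HH(\sT/R)$ has Tor-amplitude in $[-a,a]$.
\end{defn}

For a smooth proper $W$-scheme $X$ of any dimension, $\perf(X)$ has width $\leq a$ as soon as $H^q(X_k,\Omega^r)=0$ for $|q-r|>a$.

\begin{thm}[Main Theorem]\label{main}
Let $\sT$ be a smooth proper $R$-linear category of width $\leq p-1$.
\begin{itemize}
\item[(1)] Each $\HH_m(\sT/R)$ is a finite direct sum of finite projective modules over $R$ and over the rings $R/p^e$. The Hodge-to-de Rham spectral sequence degenerates over $R$, and the Hodge filtration is split.
\item[(2)] The Hodge filtration, the Gauss--Manin connection and the cyclotomic Frobenius of $\ol\sT$ make $\HP_i(\sT/R)$ a Fontaine--Laffaille module, functorially in $\sT$.
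\item[(3)] Conjecture~\ref{conj} holds for $\sT$.
\end{itemize}
\end{thm}

A bound on the width is necessary.

\begin{thm}\label{counter}
For $p\geq5$ there is a smooth projective $\Z_p$-scheme $X$ of relative dimension $p+1$ such that Conjecture~\ref{conj} is false for $\perf(X)$. This category has width $\leq p+1$.
\end{thm}

We also obtain a comparison of torsion in the manner of Fontaine--Messing. Let $\mathbf C$ be a completed algebraic closure of $W[1/p]$.

\begin{cor}\label{torsion}
Let $\sT$ be a smooth proper $W$-linear category of width $\leq p-1$. Assume that $\sT_{\mathbf C}$ is an admissible subcategory of $\perf(Y)$ for a smooth proper variety $Y$ over $\mathbf C$. Then there are non-canonical isomorphisms of $W$-modules
\[
\pi_iL_{K(1)}K(\sT_{\mathbf C})\otimes_{\Z_p}W\simeq\bigoplus_{j\in\Z}\HH_{i+2j}(\sT/W).
\]
\end{cor}

\begin{remark}
We do not decide the case of width exactly $p$, and we do not treat $p=2$ or $\Z/2$-graded categories. The coordinates $x_i$ are fixed throughout. We define the Gauss--Manin connection by its stratification (Section~\ref{GM}), and we do not use Getzler's explicit formula.
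\end{remark}

In Section~\ref{sec2} we show that the Breuil--Kisin theory of $\sT$ is a sum of cyclic pieces. The starting point is that dualizability makes the cyclotomic Frobenius invertible, as in \cite{AMN} and \cite{Ma1}. In Section~\ref{sec3} we pass through a divided power envelope to compare the Nygaard and Hodge filtrations, following the method of Breuil \cite{Br} for modules. For schemes, related structure results are due to Min \cite{Min} and Li--Liu \cite{LL}, and for $F$-gauges to Terentiuk--Vologodsky--Xu \cite{TVX}. A category has no motivic filtration, so we work with the module spectra themselves. Section~\ref{sec4} completes the proof of Theorem~\ref{main}. Section~\ref{sec5} deduces Theorem~\ref{counter} from an example of Petrov \cite{Pe}.

\section{Breuil--Kisin modules of categories of small width}\label{sec2}

\subsection{The coefficient rings}
Write $\bS[x]=\bS[x_1^{\pm1},\dots,x_d^{\pm1}]$ and $\bS[x,z]=\bS[x]\otimes\bS[z]$, and similarly over $\Z$. We make $R$ an $\bS[x,z]$-algebra by $z\mapsto p$. Topological Hochschild homology relative to such a spherical monoid algebra has a Frobenius $\varphi:\TCn\to\TP$, functorial in the monoid \cite[Section 11.1]{BMS}.

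Put $\mS=R[[z]]$, $\varphi(z)=z^p$, $E=p-z$ and $\sA=\TCn(R/\bS[x,z])$. Then
\begin{equation}\label{A}
A:=\pi_*\sA=\mS[u,t]/(ut-E),\qquad \deg u=2,\quad\deg t=-2.
\end{equation}
The homotopy rings of $\THH$ and $\TP$ are $A/t=R[u]$ and $A[1/t]$, and
\[
\varphi(u)=t^{-1},\qquad\varphi(t)=\varphi(E)t.
\]
For $d=0$ this is \cite[Proposition 11.10]{BMS}; see \cite{LW} for the normalization $E(0)=p$. The same proof applies in general, after adjoining all $p$-power roots of the $x_i$ as well as those of $z$. We choose $u$ and $t$ for $R=\Z_p$ and use their images. Setting $z=0$ gives
\[
C:=\pi_*\TCn(\ol R/\bS[x])=A/z=R[u,t]/(ut-p),\qquad\varphi(t)=pt.
\]
The homogeneous maximal ideals of $A$ all contain $p$, $u$ and $t$. Thus Nakayama's lemma applies to these elements and finitely generated graded modules.

Since $\Z_p[x]\to R$ has $p$-adically trivial cotangent complex, we have $\HH(-/\Z[x])=\HH(-/R)$ on $R$-linear categories. In particular $\pi_*\HCn(R/\Z[x])=R[\tau]$. The map $\bS[x,z]\to R$ identifies this ring with $A/u$.

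Next put $D=\pi_*\HCn(R/\Z[x,z])$. Negative cyclic homology of a regular closed immersion is the divided power envelope, completed for its filtration (cf.\ \cite[Section 5.2]{BMS}). Hence
\begin{equation}\label{D}
D_{2m}=t^{-m}\Fil^mD_0,\qquad \Fil^mD_0=\Bigl\{\sum_{n\geq\max(m,0)}r_n\frac{E^n}{n!}\;\Big|\;r_n\in R\Bigr\},
\end{equation}
and $D$ vanishes in odd degrees. There are ring maps $A\to D$ and $\iota:R[\tau]\to D$, induced by $\bS[x,z]\to\Z[x,z]\leftarrow\Z[x]$. They agree on $R$ by formal \'etaleness, and $\iota(\tau)$ is a unit multiple of $t$. The augmentation $D\to R[\tau]$ is a retraction of $\iota$.

We denote reduction modulo $p$ by a bar. The quotient of $\ol D$ by the terms with $n\geq p$ in \eqref{D} is $\ol A/u^p$. So $\iota$ induces a map of $\ol R$-algebras
\begin{equation}\label{iota}
\ol R[\tau]\to\ol A/u^p,\qquad \tau\mapsto(\text{unit})\cdot t.
\end{equation}

\subsection{Perfect modules and Frobenius}
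For a smooth proper $R$-linear category $\sT$, we write
\[
M=\TCn(\sT/\bS[x,z]),\qquad H=\HCn(\sT/R),\qquad N=M/p.
\]
For $d=0$, the following is contained in \cite[Sections 2.2 and 2.3]{Ma1}.

\begin{prop}\label{perfect}
The $\sA$-module $M$ is perfect, and the following hold.
\begin{itemize}
\item[(1)] For every $S^1$-equivariant $\THH(R/\bS[x,z])$-algebra $\sO$, we have
\[
M\otimes_\sA\sO^{hS^1}\simeq\bigl(\THH(\sT/\bS[x,z])\otimes_{\THH(R/\bS[x,z])}\sO\bigr)^{hS^1}.
\]
The analogous statement holds for $H$ over $\HCn(R/R)$.
\item[(2)] Frobenius induces an equivalence $M[1/u]\otimes_{\sA[1/u],\varphi}\sA[1/t]\simeq M[1/t]$. The same holds for $M/z=\TCn(\ol\sT/\bS[x])$ over $\TCn(\ol R/\bS[x])$.
\end{itemize}
\end{prop}
\begin{proof}
The functor $\THH(-/\bS[x,z])$ is symmetric monoidal and $\sT$ is dualizable. The module $\THH(\sT/\bS[x,z])$ is bounded below, and its quotient by $u$ is the perfect complex $\HH(\sT/R)$. It is therefore dualizable also for the uncompleted tensor product. By \cite[Theorem 2.15]{AMN}, a dualizable $S^1$-equivariant module over an even $\mathbb E_\infty$-ring with regular noetherian homotopy ring of finite dimension lies in the thick subcategory generated by the unit. This gives perfectness and (1).

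It follows that the map in (2) is a symmetric monoidal transformation between symmetric monoidal functors of $\sT$. Such a transformation is invertible on dualizable objects \cite[Proposition 4.6]{AMN}. The last assertion follows by base change.
\end{proof}

By (1) we have $M/u=H$, $N/u=\HCn(\ol\sT/\ol R)$ and $N/(u,t)=\HH(\ol\sT/\ol R)$. Since $p$ is odd, it acts as zero on $N$, so $z$ acts as $-ut$. We reduce the second assertion of (2) modulo $p$ and use the flatness of the Frobenius $F$ of $\ol R$. This gives the Cartier isomorphism
\begin{equation}\label{cartier}
F^*\pi_*(N/t)[1/u]\simeq\HP_*(\ol\sT/\ol R).
\end{equation}

We will use the Bockstein spectral sequence of a perfect $\sA$-module $X$ and a homogeneous element $f\in A$. Its first page is $\pi_*(X/f)$. The differentials $d^1,\dots,d^{r-1}$ vanish if and only if $\pi_*(X/f^r)\to\pi_*(X/f)$ is surjective. All differentials vanish if and only if $\pi_*X$ has no $f$-torsion.

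\subsection{The reduction modulo $p$}
From now until the end of Section~\ref{sec4}, we assume that $\sT$ has width $\leq p-1$. Put $\fh=\HH_*(\ol\sT/\ol R)$. The first step of the next proof is Mathew's connectivity argument \cite{Mathew}.

\begin{lemma}\label{axes}
The $\ol R$-module $\fh$ is projective, and we have $\pi_*(N/t)\simeq\fh[u]$ and $\pi_*(N/u)\simeq\fh[t]$.
\end{lemma}
\begin{proof}
Consider the maps
\[
\THH(\sT/\bS[x])/p\to N/t\to\HH(\ol\sT/\ol R).
\]
The composite is base change along $\THH(\Z_p)\to\Z_p$, and its source is bounded below. By B\"okstedt's calculation, $\pi_i\THH(\Z_p)=0$ for $0<i<2p-1$. So the fibre of the composite lies in degrees $\geq(2p-1)-(p-1)=p$, and the composite is an isomorphism on $\pi_m$ for $m\leq p-1$. Hence $\pi_*(N/t)\to\fh$ has an $\ol R$-linear section. It follows that $u$ is injective on $\pi_*(N/t)$, and that $\pi_*(N/t)\simeq\fh[u]$.

Let $V$ be the sum of $\HP_0$ and $\HP_1$ of $\ol\sT/\ol R$. By \eqref{cartier} we have $V\simeq F^*\fh$. The Hodge-to-de Rham spectral sequence runs from $\fh$ to $V$. These modules have the same rank, so its differentials have torsion images.

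Suppose that $\fh$ has nonzero torsion. Localize at a generic point $\mathfrak q$ of the support of the torsion, and let $\ell>0$ be its length there. The torsion of every page, and hence that of $V$, has length $\leq\ell$. But the torsion of $F^*\fh$ has length $p^{\operatorname{ht}\mathfrak q}\ell>\ell$. Therefore $\fh$ is torsion-free and the spectral sequence degenerates.

Suppose now that $\fh$ is not projective, and localize at a generic point $\mathfrak q$ of its non-projective locus. Then $\bigoplus_{i>0}\operatorname{Ext}^i(\fh,\ol R)$ has finite length $\ell>0$. The corresponding length for $V$ is $\leq\ell$ because $\operatorname{gr}V=\fh$, and it equals $p^{\operatorname{ht}\mathfrak q}\ell$ because $V\simeq F^*\fh$. This contradiction shows that $\fh$ is projective. The degeneration now gives $\pi_*(N/u)\simeq\fh[t]$.
\end{proof}

\begin{prop}\label{modp}
We have $\pi_*N\simeq\fh\otimes_{\ol R}\ol A$.
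\end{prop}
\begin{proof}
By Lemma~\ref{axes} and Nakayama's lemma, it suffices to show that $\pi_*N$ has no $t$-torsion. Assume the contrary. Let $d^b:\fh[u]\to\fh[u]$ be the first nonzero $t$-Bockstein differential. It is $\ol R[u]$-linear of degree $2b-1$.

Localize $\ol\mS$ at the prime $(z)$ to obtain a discrete valuation ring. Since $\fh[u]$ is torsion-free, $d^b$ remains nonzero after inverting $u$ and localizing. So the shortest cyclic torsion summand of the localization of $\pi_*N[1/u]$ has length $b$. By Proposition~\ref{perfect}(2) and $\varphi(z)=z^p$, the shortest one for $\pi_*N[1/t]$ has length $pb$. Since $\fh[t]$ is torsion-free, the $u$-Bockstein differentials of $N$ of index $<pb$ vanish.

Thus $\pi_*(N/u^{pb})$ is an iterated extension of shifts of $\fh[t]$. It has no $t$-torsion, so its $t$-Bockstein differentials vanish. By naturality, $d^b(\fh)\subset u^{pb}\fh[u]$. The left side lies in degrees $\leq p+2b-2$, and the right side in degrees $\geq2pb-p+1$. Since $2b(p-1)>2p-3$, we get $d^b=0$, a contradiction.
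\end{proof}

\subsection{The structure theorem}
The next lemma uses ideals of minors, as Faltings does in \cite[Theorem 2.1]{Fa}.

\begin{lemma}\label{strict}
Let $Q$ be a finite projective graded $\ol A$-module with $Q/(u,t)$ in degrees $[-(p-1),p-1]$, and let $\delta$ be an endomorphism of degree $-1$. Assume the following.
\begin{itemize}
\item[(a)] The pair $(Q/u^p,\delta)$ is the base change along \eqref{iota} of a finite projective graded $\ol R[\tau]$-module with an endomorphism.
\item[(b)] The pairs $(Q\otimes_{\ol A,\varphi}\ol A[1/t],\delta)$ and $(Q[1/t],\delta)$ are isomorphic.
\end{itemize}
Then the image of $\delta$ is a direct summand of $Q$.
\end{lemma}
\begin{proof}
We may localize $\ol R$ at a maximal ideal $\mathfrak m$, and $\ol\mS$ at $(\mathfrak m,z)$. Let $r$ be the rank of $\delta$ modulo $(\mathfrak m,u,t)$, and let $I$ be the ideal of its $(r+1)$-minors. We must show that $I=0$. Let $I_u,I_t\subset\ol\mS$ be the degree zero parts of $I[1/u]$ and $I[1/t]$. By (b),
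\begin{equation}\label{minors}
I_t=\varphi(I_u)\,\ol\mS.
\end{equation}

By (a) there is a homogeneous basis of $Q$ in which the matrix of $\delta$ modulo $u^p$ has entries in $\ol R[\tau]$. Choose an invertible $r\times r$ block. Then $I$ is generated by the entries $g$ of its Schur complement. Each $g$ lies in $(\mathfrak m,u,t)$ and is homogeneous of even degree at most $2(p-1)-1$, hence at most $2p-4$. Moreover
\[
g\equiv c_g\tau^{m_g}\pmod{u^p}
\]
for some $c_g\in\ol R$ and $m_g\geq0$. Note that an element of $u^p\ol A$ of degree $\leq2p-4$ is divisible by $t^2$.

Let $\mathfrak a\subset\ol R$ be generated by all the $c_g$, and let $\mathfrak b\subset\mathfrak a\cap\mathfrak m$ be generated by those with $m_g=0$. The images of $I_t$ and $I_u$ modulo $z$ are $\mathfrak a$ and $\mathfrak b$. So \eqref{minors} gives $\mathfrak a=F(\mathfrak b)\ol R\subset\mathfrak m\mathfrak a$, and hence $\mathfrak a=0$.

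Every nonzero $g$ can now be written as $u^it^jg'$ with $g'\in\ol\mS$ not divisible by $z$, where $j\geq1$ and $i-j\leq p-2$. Its $z$-adic order is $j$ in $\ol A[1/u]$ and $i$ in $\ol A[1/t]$. If $I\neq0$, choose $g$ with $j$ minimal. Then \eqref{minors} gives $pj\leq i\leq j+p-2$, which is impossible.
\end{proof}

For a finite projective graded $R$-module $L$, let $L\otimes\sA$ be the projective $\sA$-module with homotopy $L\otimes_RA$. For $e=\infty$, we interpret $X/p^e$ as $X$.

\begin{thm}\label{structure}
There are finite projective graded $R$-modules $L_e$ $(1\leq e\leq\infty)$ in degrees $[-(p-1),p-1]$, almost all zero, such that
\[
M\simeq\bigoplus_e(L_e\otimes\sA)/p^e.
\]
\end{thm}
\begin{proof}
Let $(Q^n,d^n)$ be the $p$-Bockstein spectral sequence of $M$. We show by induction that $Q^n$ is projective with $Q^n/(u,t)$ in degrees $[-(p-1),p-1]$, and that the image of $d^n$ is a direct summand. The assertion on $Q^1$ is Proposition~\ref{modp}, and the two assertions for $n$ imply the assertion on $Q^{n+1}$. It remains to treat $d^n$.

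Let $\sA'$ be an $\sA$-algebra with $p$-torsion-free homotopy. Then $Q^n\otimes_A\pi_*\sA'$ is the $n$-th page for $M\otimes_\sA\sA'$. Indeed, this holds for the first page by Proposition~\ref{modp}, and it propagates because the earlier differentials have split images. In particular the $n$-th page for $H$ is $Q^n/u$, and it has the same base change property.

By Proposition~\ref{perfect}(1), $\HCn(\sT/\Z[x,z])$ is a base change of both $M$ and $H$. Therefore
\[
Q^n\otimes_{\ol A}\ol D\simeq(Q^n/u)\otimes_{\ol R[\tau],\iota}\ol D
\]
compatibly with $d^n$. Passing to the quotient $\ol A/u^p$ gives condition (a) of Lemma~\ref{strict}. Proposition~\ref{perfect}(2) gives condition (b). This completes the induction.

Only finitely many $d^e$ are nonzero, since each of them lowers the rank. Choose $L_e$ with $L_e\otimes\ol A\simeq\operatorname{im}d^e$ for $e<\infty$, and $L_\infty$ with $L_\infty\otimes\ol A\simeq Q^\infty$. Permanent cycles lift to $\pi_*M$, which gives a map $L_\infty\otimes\sA\to M$. Classes in $Q^e$ lift to $\pi_*(M/p^e)$. So a section of $d^e$ over its image gives a map $\Sigma L_e\otimes\sA\to M/p^e$, or equivalently a map $(L_e\otimes\sA)/p^e\to M$. On mod $p$ homotopy, the two cells of its source map to representatives of the section and of $\operatorname{im}d^e$. The sum of all these maps is thus an equivalence modulo $p$, and hence an equivalence.
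\end{proof}

Put $P=\pi_*M$ and $G=\pi_*H$. The theorem gives
\begin{equation}\label{PG}
P\simeq\bigoplus_eL_e\otimes_RA/p^e,\qquad G=P/u\simeq\bigoplus_eL_e\otimes_RR[\tau]/p^e.
\end{equation}
Consequently, the homotopy of a base change of $M$ or $H$ to an algebra with $p$-torsion-free homotopy is the ordinary base change of $P$ or $G$. We use this below without further comment.

\section{The comparison between $\TCn(\ol\sT/\bS[x])$ and $\HCn(\sT/R)$}\label{sec3}

\subsection{The specialization at $z=0$}
Since $p$ is odd, $p^n/n!$ tends to zero. We can therefore define an $R[t^{\pm1}]$-algebra map
\[
\rho:D[1/t]\to C[1/t]=R[t^{\pm1}],\qquad\sum_nr_n\frac{E^n}{n!}\mapsto\sum_nr_n\frac{p^n}{n!}.
\]
On $A$ it is reduction modulo $z$. We multiply $\tau$ by a unit of $\Z_p$ so that $\rho\iota(\tau)=t$. This changes neither the Hodge filtration nor $\widetilde{\HP}$. We regard $C$ as an $R[\tau]$-algebra by $\tau\mapsto t$.

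For $m\geq0$ we have $C_{2m}=p^mt^{-m}R$. The estimate $v_p(p^n/n!)\geq\min(n,p-1)$, which also underlies Mazur's theorem, gives
\begin{equation}\label{estimate}
\rho(D')\subset C,\qquad\text{where } D'=\bigoplus_{n\leq2p-2}D_n.
\end{equation}
Here $D'$ is an $R[\tau]$-submodule of $D$. The same estimate shows that the composite $D'\to C\to C/u=\ol R[t]$ is the augmentation modulo $p$.

The two descriptions of $\HCn(\sT/\Z[x,z])$ as a base change give a natural isomorphism
\[
\alpha:P\otimes_AD\simeq G\otimes_{R[\tau]}D.
\]
Its base change along the augmentation is the identification $P/u=G$. Its base change along $\rho$ is an isomorphism
\[
c:\pi_*\TP(\ol\sT/\bS[x])\simeq\HP_*(\sT/R).
\]

\subsection{The Nygaard and Hodge filtrations}
Let $n\leq p-1$. By \eqref{PG}, the modules $G\otimes_{R[\tau]}D'$ and $G\otimes_{R[\tau]}D$ agree in degree $n$. Thus \eqref{estimate} gives a natural $R$-linear map
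\[
s=(1\otimes\rho)\circ\alpha:P_n\to(G\otimes_{R[\tau]}C)_n\qquad(n\leq p-1).
\]

\begin{thm}\label{nygaard}
The maps $s$ extend uniquely to a $C$-linear map
\[
\tilde c:\pi_*\TCn(\ol\sT/\bS[x])=P\otimes_AC\to G\otimes_{R[\tau]}C.
\]
It is an isomorphism, it is natural in $\sT$, and it induces $c$ after inverting $t$.
\end{thm}
\begin{proof}
Using \eqref{PG}, define $\tilde c$ as the $C$-linear map that agrees with $s$ on the modules $L_e/p^e$. We check that it agrees with $s$ in all degrees $\leq p-1$.

Let $\xi\in L_e/p^e$ and $f\in A$ be homogeneous with $\deg(f\xi)\leq p-1$. Write $\alpha(\xi)=\sum g_i\otimes b_i$, where the $g_i$ are homogeneous of degree $\geq-(p-1)$. Then both $b_i$ and $fb_i$ lie in $D'$. The equality $\rho(fb_i)=\rho(f)\rho(b_i)$ holds in $C$, because $C\subset C[1/t]$. Hence $s(f\xi)=\rho(f)s(\xi)$, as required. Uniqueness, naturality and the last assertion follow because $P$ is generated in degrees $\leq p-1$.

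Modulo $u$, both the source and the target are $G/p$, and $\tilde c$ is the identity by the remark following \eqref{estimate}. So $\tilde c$ is surjective by Nakayama's lemma. By \eqref{PG}, its source and target are isomorphic noetherian $C$-modules. Hence it is bijective.
\end{proof}

We transport the cyclotomic Frobenius of $\ol\sT$ to the $\varphi$-semilinear map
\[
\Psi=c\circ\varphi\circ\tilde c^{-1}:G\otimes_{R[\tau]}C\to\HP_*(\sT/R)=G[1/\tau].
\]
Let $V=\HP_i(\sT/R)$. Since $G$ has no $\tau$-torsion, $F^jV=\tau^jG_{i+2j}$ is a copy of $G_{i+2j}$. We define
\begin{equation}\label{phij}
\varphi_j(\tau^jg)=\tau^j\Psi(g\otimes1)\qquad(g\in G_{i+2j}).
\end{equation}

\begin{cor}\label{axioms}
The maps $\varphi_j$ satisfy (1) and (2) of Definition~\ref{FLdef}.
\end{cor}
\begin{proof}
Condition (1) follows from $\varphi(t)=pt$. In $C[1/u]=R[u^{\pm1}]$ we have $t=p/u$. Thus $\tau^jg\mapsto g\otimes u^{-j}$ identifies $\widetilde V$ with the degree $i$ part of $G\otimes_{R[\tau]}C[1/u]$. Since $\varphi(u^{-j})=t^j$, the sum of the $\varphi_j$ corresponds to the extension of $\Psi$ to this module. Its linearization is bijective by Proposition~\ref{perfect}(2) and the flatness of $\varphi:R\to R$.
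\end{proof}

\section{The Gauss--Manin connection and Fontaine--Laffaille modules}\label{sec4}

\subsection{The Gauss--Manin connection}\label{GM}
Take a second set of invertible variables $x'$, also mapping to $x\in R$. Let $e_1$ and $e_2$ denote the maps induced by $x\mapsto x$ and $x\mapsto x'$ on all relative theories. We use $e_1$ for module structures.

As in \eqref{D}, the ring $\Lambda=\pi_*\HCn(R/\Z[x,x'])$ is described by the completed divided power envelope of the ideal $(x'-x)$. Dividing by the terms of order $\geq2$ in $x'-x$, we obtain the square-zero extension $R[\tau]\oplus\tau^{-1}\Omega[\tau]$, in which $e_2(r)=r+dr$. The composite
\[
G\xrightarrow{\ e_2\ }\pi_*\HCn(\sT/\Z[x,x'])=G\otimes_{R[\tau]}\Lambda\to G\oplus\tau^{-1}G\otimes_R\Omega
\]
has the form $1+\nabla$. The $\tau$-linear operator $\nabla$ is the Gauss--Manin connection.

By construction $\nabla F^jV\subset F^{j-1}V\otimes\Omega$. The map $e_2$ satisfies the cocycle condition by functoriality in three sets of variables. It is thus a divided power stratification on $V$, and $\nabla$ is integrable \cite[Theorem 4.8]{BO}.

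\subsection{Frobenius in two sets of variables}
Put
\begin{gather*}
A^{(2)}=\pi_*\TCn(R/\bS[x,x',z]),\qquad C^{(2)}=\pi_*\TCn(\ol R/\bS[x,x']),\\
D^{(2)}=\pi_*\HCn(R/\Z[x,x',z]).
\end{gather*}
Let $y_i=x_i'/x_i$. Adding the variables $x'$ amounts to tensoring $\THH$ with $\THH(\bS/\bS[y^{\pm1}])=\Sigma^\infty_+K(\Z^d,2)$, which has only even cells. Hence $A^{(2)}$ is even and has no $p$-torsion or $z$-torsion, and $C^{(2)}=A^{(2)}/z$.

Define the square-zero extensions
\[
D^\flat=D\oplus\tau^{-1}D\otimes_R\Omega,\qquad C^\flat=C\oplus t^{-1}C\otimes_R\Omega.
\]
The ring $D^\flat$ is the quotient of $D^{(2)}$ by the terms of order $\geq2$ in $x'-x$. On both rings, $e_2$ sends $r\in R$ to $r+dr$ and fixes the elements defined over $\Z_p$. The map $\rho$ extends to a ring map $\rho^\flat:D^\flat[1/t]\to C^\flat[1/t]$ which commutes with $e_1$ and $e_2$. By \eqref{estimate}, it sends the part of $D^\flat$ of degree $\leq2p-2$ into $C^\flat$.

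The composite $A^{(2)}\to D^\flat\to C^\flat[1/t]$ kills $z$, so it induces a ring map
\[
\kappa:C^{(2)}[1/t]\to C^\flat[1/t].
\]
Let $\varphi^\flat$ be the endomorphism of $C^\flat[1/pt]$ given by $\varphi$ on $R$, by $d\varphi$ on $\Omega$, and by $t\mapsto pt$. It maps $C^\flat$ into $C^\flat[1/t]$, because $p$ divides $d\varphi$.

\begin{lemma}\label{kappa}
We have $\kappa\circ\varphi=\varphi^\flat\circ\kappa$ on $C^{(2)}$.
\end{lemma}
\begin{proof}
Both ring maps send $t$ to $pt$, and their target has no $p$-torsion. So it suffices to compare them on $C_0^{(2)}$. They agree on $R$. They agree on $y_i$, since $\varphi(y_i)=y_i^p$ and $\kappa(y_i)=1+dx_i/x_i$.

There is an $S^1$-equivariant $\mathbb E_\infty$-map $\Z\to\THH(\F_p)$ \cite[Section IV.4]{NS}. It gives
\[
\THH(\ol R/\bS[x,x'])\simeq\THH(\ol R/\bS[x])\otimes_\Z\HH(\Z/\Z[y^{\pm1}]).
\]
Hence $C_0^{(2)}$ contains the divided powers of the $y_i-1$. Together with $R$, they generate a subring that is dense for the filtration by the ideals $t^mC^{(2)}_{2m}$. The two maps agree on this subring, again because the target has no $p$-torsion.

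Finally, both maps are continuous to the $p$-adic topology. Indeed, $\kappa\varphi(t^mC^{(2)}_{2m})$ is divisible by $p^m$. By lifting to $A^{(2)}$, we see that $\kappa(t^mC^{(2)}_{2m})$ lies in the ideal generated by the $p^n/n!$ with $n\geq m-1$.
\end{proof}

\begin{prop}\label{horizontal}
We have $\nabla\circ\varphi_j=(\varphi_{j-1}\otimes\frac{d\varphi}{p})\circ\nabla$ on $F^jV$.
\end{prop}
\begin{proof}
Let $\varepsilon:G\otimes C\to G\otimes C^\flat$ be the $e_2$-semilinear extension of $1+\nabla$, where the tensor products are over $R[\tau]$. We use the same letter after inverting $t$. Let $\Psi^\flat:G\otimes C^\flat\to G\otimes C^\flat[1/t]$ be the $\varphi^\flat$-semilinear extension of $\Psi$. We claim that
\begin{equation}\label{claim}
\varepsilon\circ\Psi=\Psi^\flat\circ\varepsilon.
\end{equation}
Both sides are semilinear over $e_2\varphi=\varphi^\flat e_2$. By Theorem~\ref{nygaard}, it suffices to evaluate them on $s(\xi)$ for homogeneous $\xi\in L_e/p^e$.

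In $\pi_*\TCn(\sT/\bS[x,x',z])=P\otimes_AA^{(2)}$, write
\begin{equation}\label{expand}
e_2(\xi)=\sum_la_l\,e_1(\xi_l)
\end{equation}
with $\xi_l\in P$ homogeneous of degree in $[-(p-1),p-1]$. Then $\deg a_l\leq2p-2$. Map \eqref{expand} to $\pi_*\HCn(\sT/\Z[x,x',z])=G\otimes D^{(2)}$, and then to $G\otimes D^\flat$. With respect to the generators in \eqref{PG}, all coefficients have degree $\leq2p-2$. So we may apply $\rho^\flat$ as in the proof of Theorem~\ref{nygaard}, and we obtain
\[
\varepsilon(s(\xi))=\sum_l\kappa(a_l)s(\xi_l)\qquad\text{in }G\otimes C^\flat.
\]

Next, apply the cyclotomic Frobenius to \eqref{expand}; it commutes with $e_1$ and $e_2$. Map the result to $G\otimes D^\flat[1/t]$ and apply $\rho^\flat$. Since $\Psi s=c\varphi$, this gives
\[
\varepsilon(\Psi s(\xi))=\sum_l\kappa(\varphi(a_l))\,\Psi s(\xi_l).
\]
By Lemma~\ref{kappa}, the right side is $\Psi^\flat\varepsilon(s(\xi))$. This proves \eqref{claim}.

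Now let $g\in G_{i+2j}$ and write $\nabla g=\sum_l\tau^{-1}g_l\otimes\omega_l$. The $\Omega$-component of \eqref{claim} reads
\[
\nabla\Psi(g)=\sum_l\tau^{-1}\Psi(g_l)\otimes\frac{d\varphi(\omega_l)}{p}.
\]
Multiplying by $\tau^j$ and using \eqref{phij} gives the proposition.
\end{proof}

\subsection{The proof of the Main Theorem}
\begin{proof}[Proof of Theorem~\ref{main}]
Part (1) follows from \eqref{PG}, since $\HH(\sT/R)=H/\tau$. Part (2) follows from (1), Corollary~\ref{axioms}, Section~\ref{GM} and Proposition~\ref{horizontal}. The maps $\tilde c$, $c$ and $\nabla$ are natural for $R$-linear exact functors, and therefore so is the whole structure.

The complex with differential $b+p\tau B$ is the derived base change of the perfect $R[\tau]$-complex $H$ along $R[\tau]\to R[\tau^{\pm1}]$, $\tau\mapsto p\tau$. By \eqref{PG} there are no higher Tor groups. Hence $\widetilde{\HP}_i(\sT/R)=\widetilde V$, and (3) follows from (2).
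\end{proof}

\begin{proof}[Proof of Corollary~\ref{torsion}]
Under the assumption on $\sT_{\mathbf C}$, Matsumoto \cite[Theorem 1.9(2)]{Ma1} proves for large $i$ that
\[
P_i\otimes_\mS A_{\inf}[1/\mu]^\wedge_p\simeq\pi_iL_{K(1)}K(\sT_{\mathbf C})\otimes_{\Z_p}A_{\inf}[1/\mu]^\wedge_p.
\]
Extend scalars to $W(\mathbf C^\flat)$, a discrete valuation ring with uniformizer $p$. Each $A_{2m}$ is free of rank one over $\mS$. So by \eqref{PG}, the left side has the same rank and elementary divisors as $\bigoplus_j\HH_{i+2j}(\sT/W)$. This proves the corollary for large $i$, and both sides are $2$-periodic in $i$.
\end{proof}

\section{A counterexample of width $p+1$}\label{sec5}

We use the following three results.
\begin{itemize}
\item[(i)] There is a smooth projective scheme of relative dimension $p+1$ over $W(\ol\F_p)$ whose special fibre has a non-degenerate conjugate spectral sequence (Petrov \cite{Pe}).
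\item[(ii)] For a smooth variety that lifts to the Witt vectors, the differential $d_r$ of the conjugate spectral sequence vanishes unless $r\equiv1\pmod p$ (Drinfeld, Bhatt--Lurie \cite{BL}).
\item[(iii)] For a smooth $\F_p$-scheme $Y$, the spectrum $\THH(Y)$ has a complete multiplicative filtration with graded pieces $R\Gamma(Y,\tau^{\leq n}\Omega^\bullet_Y)[2n]$ for $n\geq0$. The group $\Z_p^\times$ acts by Adams operations, and $\gamma$ acts on the $n$-th piece by $\gamma^n$ \cite[Theorem 1.12, Sections 8 and 9.4]{BMS}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{counter}]
Apply Greenberg's approximation theorem \cite{Gr} to the Hilbert scheme. This lets us assume that the scheme in (i) is defined over $W(\F_q)$ for a finite field $\F_q$. We regard it as a smooth projective $\Z_p$-scheme $X$, with special fibre $Y$.

By (ii), the only possible nonzero differentials are
\[
H^0(Y,\Omega^p)\to H^{p+1}(Y,\sO)\quad\text{and}\quad H^0(Y,\Omega^{p+1})\to H^{p+1}(Y,\Omega^1).
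\]
Their ranks are the differences between the Hodge and de Rham dimensions in degrees $p$ and $p+2$, respectively. These are equal by Serre and Poincar\'e duality, so both are nonzero. Hence some nonzero $\eta\in H^{p+1}(Y,\sO)$ is killed by the map $H^{p+1}(Y,\tau^{\leq0}\Omega^\bullet)\to H^{p+1}(Y,\Omega^\bullet)$.

Since $\dim Y=p+1$, we have $\pi_{-p-1}\THH(Y)=H^{p+1}(Y,\sO)$. We view $\eta$ as a class in this group; it is fixed by the Adams operations. Let $n\geq p+1$. The class $u^n\eta$ has filtration $\geq n$, and $\mu_{p-1}\subset\Z_p^\times$ acts on it with weight $n$. By the choice of $\eta$, its component in filtration $n$ is zero.

If $u^n\eta\neq0$, it is therefore detected in a filtration $m>n$ with $m\equiv n\pmod{p-1}$. It is then detected in a subquotient of
\[
H^{p+1+2(m-n)}(Y,\Omega^\bullet).
\]
This group vanishes, because $p+1+2(m-n)\geq3p-1>2p+2$ for $p\geq5$. Thus $u^n\eta=0$.

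The finitely generated $\F_p[u]$-module $\pi_*\THH(Y)$ consequently has nonzero torsion. Since $\THH(Y)/u=\HH(Y/\F_p)$, its rank is less than $\dim\HH_*(Y/\F_p)$. The isomorphism \eqref{cartier} holds for any width, and it gives
\[
\dim\HP_0(Y/\F_p)+\dim\HP_1(Y/\F_p)<\dim\HH_*(Y/\F_p).
\]
The two sides are the dimensions, over one period, of the mod $p$ homology for the differentials $b+\tau B$ and $b+p\tau B$. By the universal coefficient theorem, the graded $\Z_p$-modules $\HP_*(X/\Z_p)$ and $\widetilde{\HP}_*(X/\Z_p)$ are not isomorphic.
\end{proof}

\end{document}
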